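\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Lop}{\mathcal L}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[The subcritical fractional Boussinesq equations]
{A short proof of global regularity for the 2D fractional Boussinesq
equations in the whole subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional Boussinesq equations with dissipation
$\Lambda^\alpha u$ and $\Lambda^\beta\theta$, $0<\alpha,\beta<1$, have unique
global $H^s$ solutions, $s>2$, whenever $\alpha+\beta>1$. This contains a recent
theorem of Stefanov, Wu, Xu and Ye and removes its other restrictions on
$\alpha$ and $\beta$. The proof is elementary. We test the vorticity equation
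against a nonnegative solution of its adjoint, and use the same solution as a
weight in the energy identity for the temperature.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda=(-\Delta)^{1/2}$ and $0<\alpha,\beta<1$. We consider on $\R^2$ the system
\begin{equation}\label{B}
\partial_tu+u\cdot\nabla u+\Lambda^\alpha u+\nabla p=\theta e_2,\qquad
\partial_t\theta+u\cdot\nabla\theta+\Lambda^\beta\theta=0,\qquad
\nabla\cdot u=0,
\end{equation}
with initial data $(u_0,\theta_0)$. The vorticity
$\omega=\partial_1u_2-\partial_2u_1$ satisfies
\begin{equation}\label{vort}
\partial_t\omega+u\cdot\nabla\omega+\Lambda^\alpha\omega=\partial_1\theta .
\end{equation}

\subsection*{Known results}
Following Jiu, Miao, Wu and Zhang \cite{JMWZ}, the range $\alpha+\beta>1$ is called
subcritical. Constantin and Vicol \cite{CV} proved global regularity for
$\beta>2/(2+\alpha)$, and Ye and Xu \cite{YX} improved this condition.
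After work of Miao and Xue \cite{MX}, Ye \cite{Ye}, and Zhou et al.\ \cite{Z},
Stefanov, Wu, Xu and Ye \cite{SWXY1} settled the subcritical range for $\alpha>2/3$.
For $\alpha\le2/3$ the best result we know is due to the same authors
\cite[Theorem 1.1]{SWXY2}. It gives global regularity for $u_0\in H^s$ and
$\theta_0\in H^s\cap L^{4/(2+\alpha)}$, $s>2$, provided that
\begin{equation}\label{old}
\begin{cases}
\beta\ge\frac{4-2\alpha}{4+\alpha}, & 0<\alpha\le\sqrt{13}-3,\\[3pt]
\beta>\max\bigl\{\frac{4-6\alpha}{\alpha},\frac{2-\alpha-2\alpha^2}{2\alpha}\bigr\},
& \sqrt{13}-3<\alpha\le\frac23 .
\end{cases}
\end{equation}
In November 2026, Li, Wu, Xu and Ye \cite{LWXY} treated the critical line
$\alpha+\beta=1$ for $\alpha>(\sqrt{57}-5)/4$ by a normal form method.
They record the subcritical problem with $\alpha$ and $\beta$ near $1/2$ as open.

\subsection*{What is new}

\begin{theorem}\label{main}
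Let $0<\alpha,\beta<1$, $\alpha+\beta>1$ and $s>2$. Let
$u_0,\theta_0\in H^s(\R^2)$ with $\nabla\cdot u_0=0$. Then \eqref{B} has a unique
global solution such that, for every $T>0$,
\[
u\in C([0,T];H^s)\cap L^2(0,T;H^{s+\alpha/2}),\qquad
\theta\in C([0,T];H^s)\cap L^2(0,T;H^{s+\beta/2}).
\]
If also $\theta_0\in L^q$ for some $q\in[1,2]$, then $\theta\in C([0,T];L^q)$.
\end{theorem}

Both cases of \eqref{old} imply $\alpha+\beta>1$, because
\[
\frac{4-2\alpha}{4+\alpha}=1-\alpha+\frac{\alpha+\alpha^2}{4+\alpha},\qquad
\frac{2-\alpha-2\alpha^2}{2\alpha}=1-\alpha+\frac{2-3\alpha}{2\alpha}.
\]
So Theorem~\ref{main} with $q=4/(2+\alpha)$ contains
\cite[Theorem 1.1]{SWXY2}, including its endpoint. It also covers all remaining
subcritical exponents, for instance every $\alpha=\beta\in(1/2,1)$.
We make no claim about the critical line.

The proof is also much shorter. In \cite{SWXY2}, each case of \eqref{old} has its own
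iteration over Lebesgue exponents, followed by a further argument to reach full
regularity. The second case uses the unknown
$\omega-\partial_1\Lambda^{-\alpha}\theta$ and commutator estimates in Besov spaces.
We need no iteration, change of unknown or Besov spaces, and no result from
\cite{SWXY1,SWXY2}. Beyond the classical local theory, we use the maximum principle,
integration by parts and the Cauchy--Schwarz inequality to bound $\|\omega\|_\infty$
directly by a sublinear power of $A\approx\sup_t\|\nabla u\|_\infty$.

\subsection*{The idea and its sources}
Let $m=\max(\alpha,\beta)$, $\mu=\min(\alpha,\beta)$ and $N=A^{1/m}$.
A point value of $\omega$ is essentially $\iint\varphi\,\partial_1\theta$, where
$\varphi\ge0$ solves the adjoint of \eqref{vort}. The entropy of $\varphi$ pays for
$\alpha/2$ derivatives, at a logarithmic cost. The energy of $\theta$, weighted by
$\varphi$, pays for $\beta/2$ derivatives, at a cost $N^{(m-\mu)/2}$ caused by the
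mismatch of the two diffusions. Frequencies above $N$ are removed by the stronger
diffusion. Up to logarithms, the total is
$N^{1-(\alpha+\beta)/2}N^{(m-\mu)/2}=N^{1-\mu}$. This is smaller than $A=N^m$
exactly when $\alpha+\beta>1$.

Testing against an adjoint solution follows Evans \cite{Ev} and Kiselev and Nazarov
\cite{KN}; see Goffi \cite{Go} for nonlocal Hamilton--Jacobi equations. The use of
the entropy of a fundamental solution goes back to Nash \cite{Na}.
Lemma~\ref{interp} is a form of the nonlinear lower bound of \cite{CV}. This form, and
its use for gradient bounds, come from the nonlocal Bernstein technique
\cite{CDV,RTW}. We include its proof.

\section{Preliminaries}

Write $\delta_hf(x)=f(x+h)-f(x)$. Integrals with no stated domain are over $\R^2$.
For $0<\gamma<1$,
\[
\Lambda^\gamma f=-c_\gamma\int\frac{\delta_hf}{|h|^{2+\gamma}}\,dh,
\qquad\text{and we set}\qquad
D_\gamma(f)=c_\gamma\int\frac{|\delta_hf|^2}{|h|^{2+\gamma}}\,dh .
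\]
Expanding the square, and using the symmetry $(x,h)\mapsto(x+h,-h)$, gives the
familiar identities
\begin{equation}\label{id}
2f\cdot\Lambda^\gamma f=\Lambda^\gamma|f|^2+D_\gamma(f),\qquad
\int f\Lambda^\gamma g=\frac{c_\gamma}2\iint
\frac{\delta_hf\,\delta_hg}{|h|^{2+\gamma}}\,dx\,dh .
\end{equation}

We use three classical facts. They hold for $s>2$ and all $\alpha,\beta\in(0,1)$.

\smallskip\noindent
\textbf{(a) Local theory} (the energy method; see \cite{CN,KP,MB}).
There is a unique solution in the Sobolev class of Theorem~\ref{main} on a maximal
interval $[0,T^*)$. If $T^*<\infty$, its $H^s$ norm is unbounded. The quantity
$Y=\|\Lambda^su\|_2^2+\|\Lambda^s\theta\|_2^2$ satisfies
\begin{equation}\label{Hs}
Y'+\|\Lambda^{s+\alpha/2}u\|_2^2+\|\Lambda^{s+\beta/2}\theta\|_2^2
\le C(1+\|\nabla u\|_\infty+\|\nabla\theta\|_\infty)Y .
\end{equation}
For this $u$, the linear equation $\partial_tf+u\cdot\nabla f+\Lambda^\gamma f=0$
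and its backward adjoint are well posed in $H^s$.

\smallskip\noindent
\textbf{(b) Maximum principle} (see \cite{CC}).
These linear equations preserve nonnegativity and do not increase $L^q$ norms,
$1\le q\le\infty$. The supremum of a nonnegative subsolution does not increase.
Indeed, $\int\Phi'(f)\Lambda^\gamma f\ge0$ for convex $\Phi$, by \eqref{id}.
In particular $\|\theta\|_2$ and $\|\theta\|_\infty$ do not increase, and
$\|u(t)\|_2\le\|u_0\|_2+t\|\theta_0\|_2$.

\smallskip\noindent
\textbf{(c) Logarithmic inequality} (see \cite{BKM,MB}).
For divergence-free $u\in H^s$,
\[
\|\nabla u\|_\infty\le C\bigl(1+\|u\|_2+\|\omega\|_\infty\log(e+\|u\|_{H^s})\bigr).
\]

All solutions below belong to $C_tH^s\cap C^1_tH^{s-1}$, and their gradients lie in
$H^1\cap L^\infty$. This justifies the computations, with pointwise relations
understood almost everywhere.

Fix a radial $\eta\in C_c^\infty(\{|x|<1\})$ with $\eta\ge0$ and $\int\eta=1$, and let
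$\eta_r=r^{-2}\eta(\cdot/r)$.

\begin{lemma}\label{interp}
For $f\in C^1(\R^2)$, $0<\gamma<1$ and $\lambda>0$, we have pointwise
\[
\lambda|\nabla f|^2\le D_\gamma(\nabla f)+C_\gamma\lambda^{2/\gamma}D_\gamma(f).
\]
\end{lemma}

\begin{proof}
Integration by parts in $h$ gives
\[
\nabla f=-\int\eta_r(h)\,\delta_h\nabla f\,dh-\int\nabla\eta_r(h)\,\delta_hf\,dh .
\]
By Cauchy--Schwarz,
$|\nabla f|^2\le Cr^\gamma\bigl(D_\gamma(\nabla f)+r^{-2}D_\gamma(f)\bigr)$.
Choose $r$ with $Cr^\gamma=1/\lambda$.
\end{proof}

\section{Reduction to a vorticity bound}

Suppose that $T^*<\infty$. Fix $T\in(0,T^*)$ and set
\[
A=3+\sup_{0\le t\le T}\|\nabla u(t)\|_\infty,\qquad L=\log A,\qquad
M=A^{1/\beta},\qquad N=A^{1/m},
\]
where $m=\max(\alpha,\beta)$ and $\mu=\min(\alpha,\beta)$ as before.
From now on, constants, including those implicit in $\lesssim$, may depend on
$\alpha,\beta,s,T^*$ and the data, but not on $T$ or $A$.
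The hypothesis of the theorem says that $\kappa=(\alpha+\beta-1)/m$ is positive.
Note that $\kappa<1$ and
\begin{equation}\label{kappa}
N^{1-\mu}=A^{1-\kappa},\qquad
M^{1-\alpha}=A^{1-(\alpha+\beta-1)/\beta}\le A^{1-\kappa}.
\end{equation}

\begin{lemma}\label{poly}
On $[0,T]$ we have $\|\nabla\theta\|_\infty\lesssim M$ and
$\|(u,\theta)\|_{H^s}\lesssim A^k$, where $k=k(\alpha,\beta,s)$.
\end{lemma}

\begin{proof}
Let $\Lop=\partial_t+u\cdot\nabla+\Lambda^\beta$. By \eqref{id},
\begin{equation}\label{sq}
\Lop(\theta^2)=-D_\beta(\theta),\qquad
\Lop|\nabla\theta|^2\le2A|\nabla\theta|^2-D_\beta(\nabla\theta).
\end{equation}
Lemma~\ref{interp} with $\lambda=2A$ gives
$\Lop(|\nabla\theta|^2+CM^2\theta^2)\le0$. The first bound follows from (b).

The right side of \eqref{Hs} is therefore at most $C_0MY$, with $C_0\ge1$.
Define $R\ge1$ by $R^\mu=C_0M$. For $\gamma\in\{\alpha,\beta\}$ and all $\xi$ we have
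$R^\mu|\xi|^{2s}\le|\xi|^{2s+\gamma}+R^{2s+\mu}$. Hence
$Y'\le R^{2s+\mu}\|(u,\theta)\|_2^2\lesssim R^{2s+\mu}$, which gives the second bound.
\end{proof}

The next section proves the following estimate.

\begin{proposition}\label{key}
$\|\omega(T)\|_\infty\lesssim A^{1-\kappa}L^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $A$ is nondecreasing in $T$, Proposition~\ref{key} bounds $\|\omega\|_\infty$ on
all of $[0,T]$. By (c) and Lemma~\ref{poly},
\[
A\lesssim A^{1-\kappa}(\log A)^3 .
\]
Thus $A$ is bounded independently of $T<T^*$. By Lemma~\ref{poly}, so is
$\|(u,\theta)\|_{H^s}$. This contradicts (a), so $T^*=\infty$.

For the last assertion, note that $u\cdot\nabla\theta\in C([0,T];L^1\cap L^2)$ and that
$e^{-t\Lambda^\beta}$ is a strongly continuous semigroup on $L^q$.
Duhamel's formula gives $\theta\in C([0,T];L^q)$.
\end{proof}

\section{Proof of Proposition~\ref{key}}

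\subsection*{Step 1. The adjoint solution and its entropy}
The space $H^{s-1}$ embeds in a H\"older space. So by Lemma~\ref{poly},
$\|\omega(T)-\eta_\varepsilon*\omega(T)\|_\infty\lesssim1$ for $\varepsilon=A^{-k'}$,
where $k'$ is a large constant. Fix $x_0\in\R^2$ and solve, backward in time on $[0,T]$,
\[
\partial_t\varphi+u\cdot\nabla\varphi=\Lambda^\alpha\varphi,\qquad
\varphi(T)=\eta_\varepsilon(x_0-\cdot).
\]
By (b), $0\le\varphi\lesssim\varepsilon^{-2}$ and $\|\varphi\|_1\le1$. By \eqref{vort},
$\frac d{dt}\int\omega\varphi=\int\varphi\,\partial_1\theta$. Therefore
\begin{equation}\label{dual}
|\omega(x_0,T)|\lesssim1+\int_0^T\Bigl|\int\varphi\,\partial_1\theta\Bigr|\,dt .
\end{equation}

Put $\rho=1+\varphi$ and $\sigma=\sqrt\rho$. Then $0\le\log\rho\lesssim L$,
$\|\sigma-1\|_2\le1$ and $\|\sigma\theta\|_2\lesssim1$. The entropy
$H=\int(\rho\log\rho-\varphi)$ satisfies
\[
0\le H\le\int\varphi\log\rho\lesssim L,\qquad
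H'=\frac{c_\alpha}2\iint\frac{\delta_h\rho\,\delta_h\log\rho}{|h|^{2+\alpha}}\,dx\,dh .
\]
If $y\ge z>0$ and $r=\log(y/z)$, then
\[
(\sqrt y-\sqrt z)^2\le(y+z)r^2\le(2+r)(y-z)r .
\]
The first inequality follows from the mean value theorem, and the second from
$r\le e^r-1$. Apply this to the two values $\rho(x)$ and $\rho(x+h)$, for which
$r\lesssim L$. With $\E=\int\rho D_\alpha(\log\rho)$, we obtain
\begin{equation}\label{ent}
\int_0^T\!\!\int D_\alpha(\sigma)\lesssim\int_0^T\E\,dt
\lesssim L\int_0^TH'\,dt\lesssim L^2 .
\end{equation}

Let $T_1=\max(T-1/A,0)$ and $\Omega=\R^2\times(0,T_1)$. Define
\[
a(h)=\|\sigma\,\delta_h\theta\|_{L^2(\Omega)},\qquad
b(h)=\|\delta_h\sigma\|_{L^2(\Omega)},\qquad
F^2=N^{m-\mu}L^2+\int_\Omega\rho D_\beta(\theta).
\]
Then $a,b\lesssim1$, $b$ is even, and $1\le F<\infty$. Moreover
\begin{equation}\label{ab}
\int\frac{a(h)^2}{|h|^{2+\beta}}\,dh\lesssim F^2,\qquad
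\int\frac{b(h)^2}{|h|^{2+\alpha}}\,dh\lesssim L^2,\qquad
b(h)\lesssim L|h|^{\alpha/2}.
\end{equation}
The first bound holds by definition and the second by \eqref{ent}. The third follows
from \eqref{ent} and Plancherel's theorem, since
$\int D_\alpha(\sigma)=2\|\Lambda^{\alpha/2}(\sigma-1)\|_2^2$ and
$|e^{ih\cdot\xi}-1|\lesssim(|h||\xi|)^{\alpha/2}$.

\subsection*{Step 2. The stronger diffusion controls small scales}
We show that, for $|h|\le1/N$,
\begin{equation}\label{small}
b(h)\lesssim|h|N^{1-\alpha/2}L\quad\text{if }\alpha\ge\beta,\qquad\quad
a(h)\lesssim|h|N^{1-\beta/2}F\quad\text{if }\alpha<\beta,
\end{equation}
and that in both cases
\begin{equation}\label{layer}
\int_{T_1}^T\Bigl|\int\varphi\,\partial_1\theta\Bigr|\,dt\lesssim M^{1-\alpha}L .
\end{equation}
Note that $|\int\varphi\,\partial_1\theta|\lesssim M$ at every time, by Lemma~\ref{poly}.

\medskip\noindent
\emph{Case $\alpha\ge\beta$.} Here $A=N^\alpha$. In the time variable $\tau=T-t$ we have
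$\partial_\tau\rho=u\cdot\nabla\rho-\Lambda^\alpha\rho$. Let $v=\nabla\log\rho$, and
consider the Fisher information $J=\int\rho|v|^2=4\|\nabla\sigma\|_2^2$.
Using $\nabla\rho=\rho v$, the symmetry of $\Lambda^\alpha$ and \eqref{id}, we find
\begin{align*}
\frac{dJ}{d\tau}&=\int\bigl(2v\cdot\nabla\partial_\tau\rho-|v|^2\partial_\tau\rho\bigr)\\
&=2\int\rho\,v_iv_j\partial_iu_j
-\int\rho\bigl(2v\cdot\Lambda^\alpha v-\Lambda^\alpha|v|^2\bigr)
\le2AJ-\int\rho D_\alpha(v).
\end{align*}
Let $\ell=\min(\tau,1/A)$, so that $A\le1/\ell$ and $0\le\ell'\le1$.
Lemma~\ref{interp} with $f=\log\rho$ and $\lambda=(3+2/\alpha)/\ell$ gives
\[
\frac d{d\tau}\bigl(\ell^{2/\alpha}J\bigr)+\ell^{2/\alpha-1}J\le C\E .
\]
Integrate from $\tau=0$, where $\ell=0$, and use \eqref{ent}. This yields
\[
\|\nabla\sigma\|_{L^2(\Omega)}^2\lesssim A^{2/\alpha-1}L^2=N^{2-\alpha}L^2,\qquad
J\lesssim\tau^{-2/\alpha}L^2\quad\text{for }\tau\le1/A .
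\]
The first bound gives \eqref{small}. The second gives
$|\int\varphi\,\partial_1\theta|=2|\int\sigma\theta\,\partial_1\sigma|
\lesssim\tau^{-1/\alpha}L$ for $T_1<t<T$. Then \eqref{layer} follows from
$\int_0^\infty\min(M,\tau^{-1/\alpha})\,d\tau=M^{1-\alpha}/(1-\alpha)$.

\medskip\noindent
\emph{Case $\alpha<\beta$.} Here $N=M$ and $A=N^\beta$. So \eqref{layer} holds because
$M/A=M^{1-\beta}\le M^{1-\alpha}$. To prove \eqref{small}, we test \eqref{sq} against a
mollification of $\rho$. Put
\[
w=\eta_{1/N}*\rho,\qquad P(h)=N^2(1+N|h|)^{-2-\alpha},\qquad
Z=N^{-\alpha}D_\alpha(\sigma).
\]
Each of $\rho(x)$ and $\rho(x+h)$ is at most twice the other plus
$2|\delta_h\sigma(x)|^2$. Also $\eta_{1/N}\lesssim P\le N^{-\alpha}|h|^{-2-\alpha}$ and
$\int P\lesssim1$. Averaging in $h$, and using \eqref{ent}, we get
\begin{equation}\label{cmp}
w\lesssim P*\rho\lesssim\rho+Z\lesssim w+Z,\qquad
A\int_\Omega Z\lesssim N^{\beta-\alpha}L^2\le F^2 .
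\end{equation}
The equation for $\varphi$ gives
\[
(\partial_t+u\cdot\nabla-\Lambda^\beta)w
=\bigl[(\Lambda^\alpha-\Lambda^\beta)\eta_{1/N}\bigr]*\varphi
+\int\nabla\eta_{1/N}(x-y)\cdot\bigl(u(x)-u(y)\bigr)\varphi(y)\,dy .
\]
We have $|\Lambda^\gamma\eta(x)|\lesssim(1+|x|)^{-2-\gamma}$, $N^\alpha\le N^\beta=A$ and
$|u(x)-u(y)|\le A|x-y|$. So the right side is bounded by
$CA\,P*\rho\lesssim A(w+Z)$. By \eqref{sq} and $|\nabla\theta|\lesssim N$,
\[
\frac d{dt}\int w|\nabla\theta|^2
\le C_1A\int w|\nabla\theta|^2-\int wD_\beta(\nabla\theta)+CAN^2\int Z .
\]
Apply Lemma~\ref{interp} with $\lambda=(C_1+1)A$ and integrate in time.
As $\int w(0)|\nabla\theta_0|^2\lesssim1$,
\[
A\int_\Omega w|\nabla\theta|^2\lesssim1+N^2\int_\Omega\bigl(wD_\beta(\theta)+AZ\bigr).
\]
Since $|\delta_h\theta|\lesssim\min(1,N|h|)$, we have $D_\beta(\theta)\lesssim N^\beta=A$.
Hence \eqref{cmp} allows us to replace $w$ by $\rho$ on both sides:
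\[
A\int_\Omega\rho|\nabla\theta|^2
\lesssim1+N^2\int_\Omega\bigl(\rho D_\beta(\theta)+AZ\bigr)\lesssim N^2F^2 .
\]
Finally, write $\delta_h\theta(x)=\int_0^1h\cdot\nabla\theta(x+rh)\,dr$ and
$\sigma(x)=\sigma(x+rh)-\delta_{rh}\sigma(x)$. For $|h|\le1/N$, \eqref{ab} gives
\[
\frac{a(h)}{|h|}\lesssim\|\sigma\nabla\theta\|_{L^2(\Omega)}+N\sup_{0\le r\le1}b(rh)
\lesssim N^{1-\beta/2}F+N^{1-\alpha/2}L\lesssim N^{1-\beta/2}F .
\]

\subsection*{Step 3. The weighted energy of the temperature}
Let $B_\gamma=\int a(h)b(h)|h|^{-2-\gamma}\,dh$. We claim that
\begin{equation}\label{Bg}
B_\gamma\lesssim N^{\gamma-(\alpha+\beta)/2}LF\qquad\text{for }m\le\gamma\le1 .
\end{equation}
By \eqref{ab}, the functions $\tilde a=a/(F|h|^{\beta/2})$ and
$\tilde b=b/(L|h|^{\alpha/2})$ have norm $\lesssim1$ in $L^2(dh/|h|^2)$.
By \eqref{small}, one of them is $\lesssim(N|h|)^{1-m/2}$ for $|h|\le1/N$.
The number $\nu=\gamma-(\alpha+\beta)/2$ satisfies $0\le\nu<1-m/2$. So Cauchy--Schwarz,
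applied separately on $|h|\le1/N$ and on $|h|>1/N$, gives
\[
\frac{B_\gamma}{N^\nu LF}=\int\tilde a\,\tilde b\,(N|h|)^{-\nu}\frac{dh}{|h|^2}\lesssim1,
\]
which is \eqref{Bg}.

Now test the first identity in \eqref{sq} against $\rho$:
\[
\frac d{dt}\int\rho\theta^2+\int\rho D_\beta(\theta)
=\int\theta^2(\Lambda^\alpha-\Lambda^\beta)\varphi .
\]
Rewrite the right side by \eqref{id}. We have
$|\delta_h(\theta^2)|\lesssim|\delta_h\theta|$ and
$\delta_h\varphi=(\sigma(x)+\sigma(x+h))\,\delta_h\sigma$. After taking absolute values,
the terms with $\sigma(x)$ and $\sigma(x+h)$ contribute equally, by the symmetry
$(x,h)\mapsto(x+h,-h)$. Cauchy--Schwarz on $\Omega$ then gives
\[
\int_\Omega\rho D_\beta(\theta)\lesssim1+B_\alpha+B_\beta\lesssim1+B_m .
\]
In the last step we used $a,b\lesssim1$ for $|h|>1$, and $|h|^{-\mu}\le|h|^{-m}$ for
$|h|\le1$. By \eqref{Bg} with $\gamma=m$,
\[
F^2\lesssim N^{m-\mu}L^2+N^{(m-\mu)/2}LF,\qquad\text{so}\qquad F\lesssim N^{(m-\mu)/2}L .
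\]
Inserting this in \eqref{Bg} with $\gamma=1$ yields
\begin{equation}\label{B1}
B_1\lesssim N^{1-\mu}L^2 .
\end{equation}

\subsection*{Step 4. The buoyancy term}
We express this term through increments by the Marchaud-type formula
\begin{equation}\label{March}
2\pi\log2\int\varphi\,\partial_1\theta
=\iint\delta_h\varphi\;\delta_{-h}\theta\;\frac{h_1}{|h|^4}\,dx\,dh .
\end{equation}
To prove it, let $g(h)=\int\varphi(x+h)\theta(x)\,dx$, a bounded $C^2$ function. Then
$\int\delta_h\varphi\,\delta_{-h}\theta\,dx=g(2h)-2g(h)+g(0)$. For a unit vector $z$, put
$\psi(r)=(g(rz)-g(0))/r$. Since $\psi(0+)=z\cdot\nabla g(0)$ and $\psi(\infty)=0$,
Frullani's integral gives
\[
\int_0^\infty\frac{g(2rz)-2g(rz)+g(0)}{r^2}\,dr
=2\int_0^\infty\frac{\psi(2r)-\psi(r)}r\,dr=-2\log2\;z\cdot\nabla g(0).
\]
Multiply by $z_1$ and integrate over the unit circle. As
$\partial_1g(0)=-\int\varphi\,\partial_1\theta$, this proves \eqref{March}.

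In \eqref{March} write $\delta_h\varphi=2\sigma\,\delta_h\sigma+(\delta_h\sigma)^2$.
For the first term use Cauchy--Schwarz on $\Omega$ and the evenness of $b$.
For the second use $|\delta_{-h}\theta|\lesssim\min(1,M|h|)\le(M|h|)^{1-\alpha}$.
By \eqref{B1} and \eqref{ab},
\[
\int_0^{T_1}\Bigl|\int\varphi\,\partial_1\theta\Bigr|\,dt
\lesssim B_1+M^{1-\alpha}\int\frac{b(h)^2}{|h|^{2+\alpha}}\,dh
\lesssim\bigl(N^{1-\mu}+M^{1-\alpha}\bigr)L^2 .
\]
Together with \eqref{dual}, \eqref{layer} and \eqref{kappa}, this gives
$|\omega(x_0,T)|\lesssim A^{1-\kappa}L^2$. No constant depends on $x_0$, so
Proposition~\ref{key} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BKM} J. T. Beale, T. Kato, A. Majda,
\emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations},
Comm. Math. Phys. \textbf{94} (1984), 61--66.

\bibitem{CDV} X. Cabr\'e, S. Dipierro, E. Valdinoci,
\emph{The Bernstein technique for integro-differential equations}, arXiv:2010.00376.

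\bibitem{CN} D. Chae, H.-S. Nam,
\emph{Local existence and blow-up criterion for the Boussinesq equations},
Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 935--946.

\bibitem{CV} P. Constantin, V. Vicol,
\emph{Nonlinear maximum principles for dissipative linear nonlocal operators and
applications}, Geom. Funct. Anal. \textbf{22} (2012), 1289--1321.

\bibitem{CC} A. C\'ordoba, D. C\'ordoba,
\emph{A maximum principle applied to quasi-geostrophic equations},
Comm. Math. Phys. \textbf{249} (2004), 511--528.

\bibitem{Ev} L. C. Evans,
\emph{Adjoint and compensated compactness methods for Hamilton--Jacobi PDE},
Arch. Ration. Mech. Anal. \textbf{197} (2010), 1053--1088.

\bibitem{Go} A. Goffi,
\emph{A priori Lipschitz estimates for nonlinear equations with mixed local and nonlocal
diffusion via the adjoint-Bernstein method}, arXiv:2207.14587.

\bibitem{JMWZ} Q. Jiu, C. Miao, J. Wu, Z. Zhang,
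\emph{The two-dimensional incompressible Boussinesq equations with general critical
dissipation}, SIAM J. Math. Anal. \textbf{46} (2014), 3426--3454.

\bibitem{KP} T. Kato, G. Ponce,
\emph{Commutator estimates and the Euler and Navier--Stokes equations},
Comm. Pure Appl. Math. \textbf{41} (1988), 891--907.

\bibitem{KN} A. Kiselev, F. Nazarov,
\emph{A variation on a theme of Caffarelli and Vasseur},
Zap. Nauchn. Sem. POMI \textbf{370} (2009), 58--72.

\bibitem{LWXY} Q. Li, J. Wu, X. Xu, Z. Ye,
\emph{Global regularity of the two-dimensional fractional Boussinesq equations with
critical dissipation}, arXiv:2611.08765.

\bibitem{MB} A. Majda, A. Bertozzi,
\emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2001.

\bibitem{MX} C. Miao, L. Xue,
\emph{On the global well-posedness of a class of Boussinesq--Navier--Stokes systems},
NoDEA Nonlinear Differential Equations Appl. \textbf{18} (2011), 707--735.

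\bibitem{Na} J. Nash,
\emph{Continuity of solutions of parabolic and elliptic equations},
Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem{RTW} X. Ros-Oton, C. Torres-Latorre, M. Weidner,
\emph{Semiconvexity estimates for nonlinear integro-differential equations},
arXiv:2306.16751.

\bibitem{SWXY1} A. Stefanov, J. Wu, X. Xu, Z. Ye,
\emph{Global regularity results of the 2D fractional Boussinesq equations},
Math. Ann. \textbf{391} (2025), 5965--6012.

\bibitem{SWXY2} A. Stefanov, J. Wu, X. Xu, Z. Ye,
\emph{Global regularity of the 2D fractional Boussinesq equations with subcritical
dissipation}, arXiv:2606.03680.

\bibitem{Ye} Z. Ye,
\emph{Global smooth solution to the 2D Boussinesq equations with fractional dissipation},
Math. Methods Appl. Sci. \textbf{40} (2017), 4595--4612.

\bibitem{YX} Z. Ye, X. Xu,
\emph{Global well-posedness of the 2D Boussinesq equations with fractional Laplacian
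dissipation}, J. Differential Equations \textbf{260} (2016), 6716--6744.

\bibitem{Z} D. Zhou, Z. Li, H. Shang, J. Wu, B. Yuan, J. Zhao,
\emph{Global well-posedness for the 2D fractional Boussinesq equations in the subcritical
case}, Pacific J. Math. \textbf{298} (2019), 233--255.

\end{thebibliography}
\end{document}
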